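# Plane-like minimizers in random media: the critical dimension and rates of homogenization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study hypersurfaces of $\mathbb R^d$ that minimize a randomly weighted area. For smooth, nondegenerate, isotropic Gaussian weights of arbitrary contrast, we prove that stationary plane-like minimizers exist if and only if $d\ge6$. For $d\ge 6$ their height has stretched-exponential tails, and the bias of the cell formula for the surface tension is $O(1/t)$, which is optimal in general. For general two-phase media of finite range, we bound the bias by $Ct^{-1+1/d}(\log t)^{1/d}$ in every dimension and direction.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$, $n=d-1$ and $x=(x',x_d)$. For a set $A$ of locally finite perimeter with outer normal $\nu_A$, put
$$\mu_A(U)=\int_{\partial^*A\cap U}g(x,\nu_A)\,d\mathcal H^n ,\qquad 1\le g\le\Lambda ,$$
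where $g$ is a random Borel function. This is the two-phase case of the energies studied by Bach and Ruf [BR]. For a bounded open set $U$ and a half-space $H'$, let
$$\tau(U,H')=\inf\{\mu_A(U):A\triangle H'\Subset U\}.$$
Let $H^\nu_u=\{x\cdot\nu<u\}$. Let $Q^\nu_{t,\ell}$ be an open box centred at $0$, with side $\ell$ in direction $\nu$ and all other sides $t$. The cell formula for the surface tension is
$$X^\nu_{t,\ell}=t^{-n}\tau(Q^\nu_{t,\ell},H^\nu_0),\qquad g_{\rm hom}(\nu)=\lim_{t\to\infty}X^\nu_{t,t}.$$

We consider two classes of media. For both, the limit exists almost surely and is deterministic [BR].

**(FR) Finite-range media.** There are i.i.d. variables $(\xi_z)_{z\in\mathbb Z^d}$ and $r_0<\infty$ such that, for every $z$, the restriction of $g(z+\cdot,\cdot)$ to $[0,1)^d$ is the same measurable function of $(\xi_{z+y})_{|y|\le r_0}$. No continuity, convexity or isotropy is assumed.

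**(G) Isotropic Gaussian media.** Here $g(x,\nu)=a(x)=F(G(x))$ and $G=\rho*\xi$, where $\xi$ is white noise and $0\ne\rho\in C_c^\infty(B_1)$ is radial. The function $F:\mathbb R\to[1,\Lambda]$ is $C^2$, with $F'$ and $F''$ bounded. No smallness is assumed.

Class (G) is contained in (FR). In class (G), $g_{\rm hom}$ is a constant $\sigma\ge1$. We then take $\nu=e_d$, drop it from the notation, and write $H=\{x_d<0\}$.

A set $A$ is an *entire minimizer* if no compactly supported modification lowers its energy. We write $\Gamma$ for the closure of $\partial^*A$.

**Definition.** A *plane-like minimizer* is a random entire minimizer $A$, possibly defined on an extension of the probability space, with two properties. The law of $(a,A)$ is invariant under horizontal translations. And, with $\mathcal C=[0,1]^n\times\mathbb R$,
$$\mathbb E\Big[|(A\triangle H)\cap\mathcal C|+\int_{\Gamma\cap\mathcal C}x_d^2\,d\mathcal H^n\Big]<\infty .$$
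The width is thus measured in mean square, rather than uniformly as in periodic media.

### 1.2 Previous results

Caffarelli and de la Llave [CL] constructed plane-like minimizers in periodic media. Bach and Ruf [BR] showed that the uniform version of this property can fail in an ergodic layered medium. They also showed that the cell formula stays asymptotically valid when $\ell\to\infty$ arbitrarily slowly, and they bounded its fluctuations. They left open the size of the bias $\mathbb EX^\nu_{t,t}-g_{\rm hom}(\nu)$ and quantitative estimates on minimizers.

For short-range disorder, physics predicts that $d=5$ is the critical dimension for roughness [HH, F]. The best rigorous results I know are the following.

- Dembin, Elboim, Hadas and Peled [DEHP] proved the prediction in the *harmonic approximation*, where the surface is a lattice graph with exactly quadratic elastic energy. That surface is localized for $d\ge6$ and delocalized for $d\le5$. Its height in a box of side $t$ is $O(t^{(5-d)/4})$ for $d\le4$ and $O(\log t)$ for $d=5$.
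- For actual minimal cuts, Bassan, Gilboa and Peled [BGP] proved localization in a coordinate direction of $\mathbb Z^d$, $d\ge4$, for *sufficiently concentrated* disorder. There the lattice pins the interface. Localization in high dimensions is expected more generally [DG].
- In the plane, Howard and Newman [HN] proved the wandering bound $3/4$ for Euclidean first-passage percolation. Absence of bigeodesics on $\mathbb Z^2$ was recently announced in [O].

For the bias, planar first-passage percolation has the rates $t^{-1/2}\log t$ of Alexander [A] and $(\log t/t)^{1/2}$ of Tessera [Te]. I know of no earlier rate for $d\ge3$. The theory of Armstrong and Smart [AS] requires uniform convexity.

### 1.3 Results

Constants $C,c>0$ depend only on $d$ and the medium, unless stated otherwise.

**Theorem 1 (critical dimension).** *Assume (G).*

*(a) If $d\ge6$, a plane-like minimizer exists, and it satisfies*
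$$\mathbb P\big(\operatorname{ess\,sup}\{|x_d|:x\in A\triangle H,\ |x'|<1\}>u\big)\le C\exp(-u^c).$$

*(b) If $2\le d\le5$, $F'>0$ and $\int\rho\neq0$, no plane-like minimizer exists.*

In particular, for $d\ge6$ the random metric $a^{2/n}dx^2$ almost surely contains entire area-minimizing hypersurfaces.

**Theorem 2 (the cell formula).** *Assume (G), and let $2\le\ell\le t$.*

*(a) If $d\ge6$, then*
$$0\le\mathbb EX_{t,t}-\sigma\le C/t,\qquad \mathbb P(X_{t,\ell}\ne X_{t,t})\le Ct^n\exp(-\ell^c).$$
*If $\sup F/\inf F$ exceeds a dimensional constant, then also $\mathbb EX_{t,t}-\sigma\ge c/t$ for large $t$.*

*(b) If $d\le5$ and $\ell\ge t^{(5-d)/4}(\log t)^C$, then $\mathbb P(X_{t,\ell}=X_{t,t})\to1$ as $t\to\infty$.*

**Theorem 3 (a rate in every dimension).** *Assume (FR). For all $d\ge2$, all unit vectors $\nu$, all $t\ge2$ and all $u>0$,*
$$-\frac Ct\le \mathbb EX^\nu_{t,t}-g_{\rm hom}(\nu)\le C\,\frac{(t\log t)^{1/d}}t,\qquad \mathbb P\big(|X^\nu_{t,t}-\mathbb EX^\nu_{t,t}|>ut^{-n/2}\big)\le Ce^{-cu^2}.$$

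All three theorems concern two phases. Theorems 1 and 2 use isotropy, so they do not settle the lattice problem at strong disorder. The exponent in Theorem 3 is not claimed to be optimal.

### 1.4 The main ideas

For Theorem 3, the *expected* minimal energy of a cube is a convex function of its boundary data. Concentration holds for all boundary data at once, by coarse-graining and a union bound as in [A]. Jensen's inequality then averages the unknown boundary data of a large minimizer into planar data.

For Theorem 1(a), we deform the surface and the noise together. This preserves the law of the noise, so concentration makes the first variation small. That principle comes from [DEHP], where the first variation is exactly the Laplacian of the height. Deformations of the noise are also used in [BD].

Here the first variation is the divergence of a random stress, and we must relate it to the height. Isotropy makes the stress symmetric. Testing with the bending displacements of plate theory then shows that $\partial_{ij}M_{ij}$ is small, where $M$ is the first moment of the stress in the height variable. Theorem 3 yields $M=\sigma\varphi I+O(h^{1-\gamma})$, where $\varphi$ is the height function and $h$ is its size. This gives an inequality of the form $h\le Ch^{1-\gamma}$.

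## 2. Standard facts

We write $P(A;U)$ for perimeter, $B_r$ for balls in $\mathbb R^d$, and $B'_r$ for balls in $\mathbb R^n$. Probability spaces are complete and minimizers are selected measurably. The following facts are in [M, Chapters 16, 21, 22, 26].

The energy is submodular:
$$\mu_{A\cup E}+\mu_{A\cap E}\le\mu_A+\mu_E. \tag{2.1}$$
Gluing two sets along the boundary of a box or ball costs at most $\Lambda$ times the measure of the set where their traces differ. For disjoint open sets $U_i\subset U$,
$$\tau(U,H')\le\sum_i\tau(U_i,H')+\Lambda\,\mathcal H^n\Big(\partial H'\cap U\setminus\bigcup_i U_i\Big). \tag{2.2}$$
An entire minimizer has $\mathcal H^n(\Gamma\setminus\partial^*A)=0$. For $x\in\Gamma$ and all $r>0$, it satisfies
$$cr^n\le\mathcal H^n(\Gamma\cap B_r(x))\le Cr^n,\qquad |A\cap B_r(x)|,\ |B_r(x)\setminus A|\ge cr^d. \tag{2.3}$$

**$\varepsilon$-regularity (De Giorgi, Tamanini).** Given $\Lambda'$, there are $c_0,c_1,C>0$ with the following property. Suppose that $P(E;B_2)\le P(E';B_2)+\Lambda'|E\triangle E'|$ whenever $E\triangle E'\Subset B_2$, and that $|(E\triangle H)\cap B_2|\le c_0$. Then in $B'_{c_1}\times(-c_1,c_1)$ the set $E$ is the subgraph of a function with $C^{1,1/4}$ norm at most $C$.

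## 3. Averaging boundary data: proof of Theorem 3

Assume (FR). Let $Q$ be an open cube of side $t$ centred at $0$, of any orientation. Let $1\le r\le t/4$ and $S=\{x\in Q:\operatorname{dist}(x,\partial Q)<r\}$. For measurable $E$, define
$$f(E)=\inf_A\Big\{\mu_A(Q)+\frac\Lambda r|(A\triangle E)\cap S|\Big\},\qquad\bar f(E)=\mathbb Ef(E).$$
Gluing along the concentric cubes with boundary in $S$, and averaging over these cubes, gives
$$\tau(Q,H')\le f(H')+\Lambda\mathcal H^n(\partial H'\cap S) \tag{3.1}$$
for every half-space $H'$.

**Lemma 3.1.** *Let $Z$ be $f(E)$ or $\tau(U,H')$. If $Z\le b$ always, with $b\ge1$, then $\mathbb P(|Z-\mathbb EZ|>u)\le Ce^{-cu^2/b}$.*

*Proof.* Fix $\xi$ and a competitor $A$ within $1$ of the infimum. Its perimeter in any ball of radius $r_0+\sqrt d$ is at most $C$. To see this, replace $A$ in the ball by $\emptyset$ in the first case, or by $H'$ in the second.

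Let $\alpha_z$ be $\Lambda$ times this perimeter for the ball centred at $z\in\mathbb Z^d$. Then $\sum\alpha_z^2\le Cb$, and for all $\xi'$,
$$Z(\xi')\le Z(\xi)+1+\sum_z\alpha_z1_{\{\xi_z\ne\xi'_z\}}.$$
Talagrand's inequality [Ta] states that $\mathbb P(\mathcal B)\,\mathbb P(d_T(\cdot,\mathcal B)\ge v)\le e^{-v^2/4}$, where $d_T(\xi,\mathcal B)=\sup_{|\alpha|_2\le1}\inf_{\xi'\in\mathcal B}\sum\alpha_z1_{\{\xi_z\neq\xi_z'\}}$. It gives
$$\mathbb P(Z\le v)\,\mathbb P(Z\ge v+u+1)\le e^{-cu^2/b}\quad\text{for all }v.$$
This is concentration about a median, and hence about the mean. ∎

**Lemma 3.2.** *Suppose $r^d\ge C_0t\log t$, with $C_0$ large. There is a deterministic function $k\ge0$, supported in $B_{Ct}$, with $\int k\le t^d(1+Cr/t)$, such that the following holds. For each $z\in\mathbb Z^d$, with probability at least $1-Ce^{-cr^d/t}$,*
$$\bar f(A-x)\le\int k(y-x)\,d\mu_A(y) \tag{3.2}$$
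*for all $x\in z+[0,1)^d$ and all sets $A$ of locally finite perimeter.*

*Proof.* Take $z=0$. Call the cubes of the grid $r\mathbb Z^d$ cells. For a union of cells $E$, let $N(E)$ count the cell faces that meet $S$ and separate $E$ from its complement. Since $S$ is connected, these faces and one bit determine $E\cap S$. So for each value of $N$ there are at most $2(Ct^d)^N$ possible sets $E\cap S$.

The shell $S$ is uniformly bi-Lipschitz to $\partial Q\times(0,r)$, so its $L^1$ Poincaré constant is at most $Ct$. Testing with $A=\emptyset$ and $A=\mathbb R^d$ gives
$$f(E)\le\frac\Lambda r\min(|E\cap S|,|S\setminus E|)\le CN(E)\,t\,r^{n-1}.$$
For $N(E)\ge1$, Lemma 3.1 shows that
$$\bar f(E)\le f(E)+N(E)r^n \tag{3.3}$$
fails with probability at most $Ce^{-cN(E)r^d/t}$. For $N(E)=0$ both sides vanish. By a union bound, (3.3) holds for all unions of cells with the stated probability.

Given $A$, let $E$ be the union of the cells in which $A$ has density above $1/2$. Let $S^*$ be the $10dr$-neighbourhood of $\partial Q$, and let $x\in[0,1)^d$. The relative isoperimetric inequality, in single cells and in pairs of adjacent cells, gives
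$$r^{-1}|(A\triangle E)\cap S|+N(E)r^n\le CP(A;x+S^*).$$
Also $|((A-x)\triangle A)\cap S|\le CP(A;x+S^*)$ and $Q\setminus(x+Q)\subset x+S^*$.

The function $\bar f$ is $(\Lambda/r)$-Lipschitz in $L^1(S)$. Using (3.3), with $A$ as a competitor for $f(E)$, we obtain
$$\bar f(A-x)\le\mu_A(x+Q)+C\mu_A(x+S^*).$$
Take $k=1_Q+C1_{S^*}$. ∎

**Convexity.** By (2.1), $f$ is submodular, and therefore so is $\bar f$. Extend $\bar f$ to bounded functions by the Choquet integral
$$\bar f(w)=\int_{\mathbb R}\bar f(\{w>u\})\,du.$$
This extension is positively homogeneous, unchanged by adding constants, and $(\Lambda/r)$-Lipschitz in $L^1(S)$.

Repeatedly replacing two sets by their union and intersection turns any finite family into a nested one. Hence $\bar f(\sum_i1_{E_i})\le\sum_i\bar f(E_i)$. By approximation, for bounded, compactly supported $\omega\ge0$,
$$\bar f\Big(\int1_A(\cdot+x)\,\omega(x)\,dx\Big)\le\int\bar f(A-x)\,\omega(x)\,dx. \tag{3.4}$$
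Write
$$\bar f_\nu=\bar f(y\mapsto-\nu\cdot y)=\int\bar f(H_u^\nu)\,du\le\Lambda t^d.$$

*Proof of Theorem 3.* The concentration bound is Lemma 3.1.

For the lower bound, pack the mid-plane of a huge cube with $\mathbb Z^d$-translates of $Q^\nu_{t,t}$. Leave gaps of bounded width, and keep the centres within $\sqrt d$ of the plane. Joining the competitor in each translate to the plane costs at most $Ct^{n-1}$. Thus $g_{\rm hom}(\nu)\le\mathbb EX^\nu_{t,t}+C/t$.

For the upper bound, let $t$ be large and put
$$Q=Q^\nu_{t,t},\qquad t'=2t+4\sqrt d,\qquad L=(t')^2,\qquad r=(Ct\log t)^{1/d}.$$
If $C$ is large, (3.2) holds for all $x\in Q^\nu_{L+t,L+t}$ with probability at least $1-1/t$.

Let $A$ be any competitor for $X^\nu_{L,L}$, and let $\omega$ be the indicator of $Q^\nu_{L+t,L+t}$. For $y\in Q$, the translate of this cube by $y$ contains $A\triangle H_0^\nu$. Therefore
$$\int1_A(y+x)\,\omega(x)\,dx=\text{const}-(L+t)^n\,\nu\cdot y .$$
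On the above event, (3.4) and (3.2) give
$$(L+t)^n\bar f_\nu\le t^d(1+Cr/t)\big(\mu_A(Q^\nu_{L,L})+CtL^{n-1}\big).$$
Minimizing over $A$ and taking expectations, we get
$$t^{-d}\bar f_\nu\le\mathbb EX^\nu_{L,L}+Cr/t. \tag{3.5}$$

Now let $|u|\le t/2-r-\sqrt d$. The cube $Q^\nu_{t',t'}$ contains $2^n$ disjoint translates $z_i+Q$, with $z_i\in\mathbb Z^d$ and $|z_i\cdot\nu+u|\le\sqrt d$. By (2.2), (3.1) and the Lipschitz bound on $\bar f$,
$$(t')^n\,\mathbb EX^\nu_{t',t'}\le2^n\bar f(H_u^\nu)+Crt^{n-1}.$$
Integrate over $u$ and use (3.5). This gives
$$\mathbb EX^\nu_{t',t'}\le\mathbb EX^\nu_{t'^2,t'^2}+C(t'\log t')^{1/d}/t'.$$
Summing along $t',t'^2,t'^4,\dots$ proves the theorem. ∎

## 4. Deforming the surface and the noise

From now on assume (G). The noise lives on $\mathbb R^d$, or on a large torus and is then extended periodically. Put
$$\Xi(x)=1+\sup\{|\xi(\psi)|:\psi\in C_c^\infty(B_3(x)),\ \|\psi\|_{C^d}\le1\}.$$
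White noise lies in $H^{-d}_{\rm loc}$ almost surely. By Fernique's theorem, the supremum of $\Xi$ over a ball of fixed radius has Gaussian tails.

For a diffeomorphism $\Phi$, define
$$\xi^\Phi(\psi)=\xi\big(\sqrt{\det\nabla\Phi}\;\psi\circ\Phi\big).$$
This is again white noise, and $(\xi^\Phi)^\Psi=\xi^{\Psi\circ\Phi}$. We write $\mu^\Phi$ and $\tau^\Phi$ for quantities computed from $\xi^\Phi$.

Since $\rho$ is radial, the matrix $\nabla\rho(z)\otimes z$ is symmetric. For a smooth field $e$ of symmetric matrices, set
$$k_{e,x}(y)=\int_0^1(\nabla\rho(z)\otimes z):e(x-uz)\,du+\tfrac12\rho(z)\operatorname{tr}e(y),\qquad z=x-y,$$
and
$$\mathcal S(e)=\int_{\partial^*A}\big\{a\,(I-\nu_A\otimes\nu_A):e+F'(G)\,\xi(k_{e,x})\big\}\,d\mathcal H^n(x).$$
We write $\mathcal S_V$ when the integral is restricted to $x\in V$.

For constant $e$, the integrand equals $T(x):e$, where the *stress* $T$ is symmetric and $|T|\le C\Xi$. Freezing $e$ at $x$ gives
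$$\Big|\mathcal S_V(e)-\int_{\partial^*A\cap V}T:e\Big|\le C\int_{\partial^*A\cap V}\Xi(x)\,\|\nabla e\|_{C^d(B_1(x))}. \tag{4.1}$$

**Lemma 4.1.** *Let $v$ be a smooth vector field with $\|\nabla v\|_{C^{d+1}}\le C$. Let $e(v)$ be the symmetric part of $\nabla v$, and let $\Phi=\mathrm{id}+\delta v$ with $|\delta|\le c$. Then*
$$\big|\mu^\Phi_{\Phi A}(\Phi V)-\mu_A(V)-\delta\,\mathcal S_V(e(v))\big|\le C\delta^2\int_{\partial^*A\cap V\cap(\operatorname{supp}v+B_3)}\Xi^2 .$$

*Proof.* By the area formula, $\mu^\Phi_{\Phi A}(\Phi V)$ is the integral over $\partial^*A\cap V$ of $F(\xi(K_{\delta,x}))$ times the tangential Jacobian of $\Phi$. Here
$$K_{\delta,x}(y)=\sqrt{\det(I+\delta\nabla v(y))}\;\rho\big(x-y+\delta(v(x)-v(y))\big).$$
This kernel is supported in $B_2(x)$, and its first two $\delta$-derivatives are bounded in $C^d$. At $\delta=0$ its derivative is
$$\nabla\rho(z)\cdot(v(x)-v(y))+\tfrac12\rho(z)\operatorname{div}v(y).$$
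This equals $k_{e(v),x}(y)$, because $\nabla\rho(z)\otimes z$ is symmetric. The tangential Jacobian has derivative $(I-\nu_A\otimes\nu_A):e(v)$. Taylor's formula finishes the proof. ∎

In the next lemma, $\mathcal E(\xi)$ is the minimum of the energy plus a deterministic term, over a deterministic class of sets. We assume that the minimizing surfaces $\Gamma$ have uniformly bounded area and satisfy the upper bound in (2.3).

**Lemma 4.2.** *The Gaussian gradient of $\mathcal E$ is almost surely $\rho*(F'(G)\mathcal H^n|_\Gamma)$. Suppose $\Phi$ is the identity outside a set $V$ of diameter at most $Cr$, with $r\ge1$. Then for $q\ge2$,*
$$\mathbb E|\mathcal E(\xi^\Phi)-\mathcal E(\xi)|^q\le(Cq\,r^n)^{q/2}\;\mathbb P(\operatorname{dist}(\Gamma,V)\le1).$$

*Proof.* The function $\mathcal E$ is Lipschitz along $L^2$ shifts of $\xi$. It is therefore almost surely Gâteaux differentiable, and this derivative is its Sobolev gradient [Bo, §5.11]. The energy of a fixed minimizer touches $\mathcal E$ from above, which identifies the gradient.

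By the upper density bound, the squared $L^2(V)$ norm of the gradient is at most $Cr^n1_{\{\operatorname{dist}(\Gamma,V)\le1\}}$.

Apply Pisier's inequality $\|Y-\mathbb EY\|_q\le C\sqrt q\,\|\,|\nabla Y|\,\|_q$ [P] conditionally on the noise outside $V$. The noises $\xi$ and $\xi^\Phi$ have the same law and agree outside $V$. So $\mathcal E(\xi)$ and $\mathcal E(\xi^\Phi)$ have the same conditional mean, and the claim follows. ∎

## 5. Flatness and stress at one scale

Fix a radial probability density $\chi\in C_c^\infty(B'_1)$, and let $\chi_s=s^{-n}\chi(\cdot/s)$.

**Proposition 5.1.** *Fix $\kappa\ge1$. There are $\gamma\in(0,1/160]$ and $s_0$ with the following property. Let $s\ge s_0$, and let all periods of the noise be at least $s/\kappa$. There is an event $\Omega_s$, determined by the noise in $B_{s^2}$, with $\mathbb P(\Omega_s^c)\le e^{-s^\gamma}$, on which $\Xi\le s^\gamma$ in $B_{s^2/2}$ and the following holds.*

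*If $A$ is an entire minimizer and $A\triangle H\subset\{|x_d|\le s^{1+\gamma}\}$ over $B'_{s^2}$, then there is $b$ with $|b|\le2s^{1+\gamma}$ such that*

*(i) $A\triangle\{x_d<b\}\subset\{|x_d-b|\le s^{1-20\gamma}\}$ over $B'_{4s}$;*

*(ii) $\big|\int_\Gamma\chi_s(x')T_{ij}\,d\mathcal H^n-\sigma\delta_{ij}\big|\le s^{-2\gamma}$ for $1\le i,j\le n$.*

*Proof.* Set $\theta=1/(32d)$ and
$$R=s^{1+\theta},\quad\varepsilon=R^{-1/16},\quad l=R^{1/4},\quad r=R^{3/8},\quad t=R^{1/2},\quad\bar t=R^{3/4}.$$
The ratios $l/t$, $r/t$, $t/\bar t$ and $\bar t/R$ are at most $\varepsilon$. We require $\gamma\le\theta/2$, and fix $\gamma$ at the end of Step 3.

The event $\Omega_s$ will be an intersection of polynomially many events. Each involves a region of diameter $o(s)$, so periodicity does not affect its probability. Besides the bound on $\Xi$, we include the following two events, and a third in Step 4.

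- **(E1)** Inequality (3.2) holds for $Q=(-t/2,t/2)^d$ and all $x\in B_{5R}$.
- **(E2)** We have $\tau(Q',H')\le(\sigma+\varepsilon)l^n$ for every cube $Q'\subset B_{5R}$ of side $l$ and every half-space $H'$ bounded by a mid-plane of $Q'$.

Lemma 3.2 controls (E1). For (E2), apply Theorem 3 to a polynomially fine net of positions and orientations of cubes of side $l-1$. Passing from the net to an arbitrary $Q'$ costs $Cl^{n-1}$ by gluing. Both events fail with probability at most $C\exp(-cR^{1/8})$.

Let $\zeta(x)=\min\{1,(3-|x|/R)_+\}$. Let $\omega$ be a standard even mollifier on $\mathbb R^d$ at scale $\bar t$.

**Step 1: a lower bound.** Tile a huge cube by a uniformly shifted grid of translates of $Q$. By (2.2) and stationarity, $\int\mathbb E\tau(Q,H^\nu_u)\,du\ge\sigma t^d$. By (3.1), $\bar f_\nu\ge(\sigma-C\varepsilon)t^d$ for every unit vector $\nu$.

Let $w=1_A*\omega$ and $x\in B_{3R}$. On $x+Q$ we have $|\nabla^2w|\le C\bar t^{-d-1}\mu_A(B_{2\bar t}(x))$. Compare $w(x+\cdot)$ with its linearization, using the Lipschitz bound on $\bar f$. Then (3.4) and (E1) give
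$$(\sigma-C\varepsilon)|\nabla w(x)|\le t^{-d}\iint\omega(z-x)k(y-z)\,dz\,d\mu_A(y)+Ct\,\bar t^{-d-1}\mu_A(B_{2\bar t}(x)).$$
Integrate against $\zeta$ and use (2.3). Together with the usual mollification estimates, this yields
$$\sigma\int\zeta|\nabla w|\le\int\zeta\,d\mu_A+C\varepsilon R^n,\qquad\int_{B_{4R}}|\nabla w|\le CR^n,\qquad\int_{B_{3R}}|w-1_A|\le C\varepsilon R^d. \tag{5.1}$$

**Step 2: an upper bound.** Let $E$ be any set with $P_E:=P(E;B_{4R})<\infty$. We construct a set $\tilde E$ such that
$$\int\zeta\,d\mu_{\tilde E}+\frac\Lambda R|(\tilde E\triangle E)\cap B_{3R}|\le\sigma\int\zeta|D1_E|+C_2\varepsilon P_E. \tag{5.2}$$

On each cube of the grid $t\mathbb Z^d$, replace $1_E*\omega$ by its first-order Taylor polynomial at the centre. Call the result $\hat w$. Summing over the grid cubes near $B_{7R/2}$, we have
$$\sum t^d\sup|\nabla^j(1_E*\omega)|\le C\bar t^{1-j}P_E\qquad(j=1,2).$$
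Let $\mathcal N$ be the closed $\sqrt d\,l$-neighbourhood of the grid faces. Within $B_{7R/2}$ it follows that $\int|D\hat w|\le CP_E$ and
$$\int\zeta|D\hat w|\le\int\zeta|D1_E|+C\varepsilon P_E,\qquad|D\hat w|(\mathcal N)\le C\varepsilon P_E,\qquad\int|\hat w-1_E|\le C\varepsilon RP_E .$$

In each grid cube, a level set $\{\hat w>u\}$ is a half-space or is trivial. In the grid cubes meeting $B_{3R}$, cover its boundary outside $\mathcal N$ by the mid-planes of disjoint $l$-cubes contained in the grid cube. Insert competitors from (E2) into these $l$-cubes.

The covered part now costs at most $\sigma+2\varepsilon$ per unit area, and the rest costs at most $\Lambda$ per unit area. The set has changed on a volume of at most $l$ times its perimeter. By the coarea formula, some level $u\in(0,1)$ gives (5.2).

**Step 3: flatness.** Let $E$ minimize, among indicator functions,
$$J(w')=\int_{B_{4R}}(\sigma\zeta+C_2\varepsilon)|Dw'|+\frac{2\Lambda}R\int_{B_{3R}}|w'-1_A| .$$
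By coarea and (5.1),
$$J(1_E)\le J(w)\le\int\zeta\,d\mu_A+C\varepsilon R^n.$$
Now glue $\tilde E$ into $A$ along $\partial B_u$, and average over $u\in(2R,3R)$. The minimality of $A$ and (5.2) give
$$\int\zeta\,d\mu_A\le\int\zeta\,d\mu_{\tilde E}+\frac\Lambda R|(\tilde E\triangle A)\cap B_{3R}|\le J(1_E)-\frac\Lambda R|(E\triangle A)\cap B_{3R}| .$$
Hence $|(E\triangle A)\cap B_{3R}|\le C\varepsilon R^d$.

The rescaled set $E/R$ satisfies the almost-minimality hypothesis of $\varepsilon$-regularity with $\Lambda'=2\Lambda$. Its $L^1$ distance from $H$ in $B_2$ is at most $Cs^{-\theta/2}$. So $E$ is a subgraph in a cylinder of size $c_1R$. Interpolating between $L^1$ and $C^{1,1/4}$, its slope is at most $s^{-c}$.

By (2.3), every point of $\Gamma$ over $B'_{4s}$ lies within $C\varepsilon^{1/d}R\le Cs^{1-\theta}$ of that graph. This part of $\Gamma$ therefore lies in a horizontal slab of thickness $s^{1-c'}$, where $c'>0$ does not depend on $\gamma$. Taking $\gamma\le\min(\theta/2,\,c'/20,\,1/160)$ proves (i).

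**Step 4: the stress.** Let $\lambda=s^{1-10\gamma}$ and $\delta=s^{-5\gamma}$. Let $U$ range over the half-open cubes of the grid $\lambda\mathbb Z^n$ that meet $B_s'$. Let $\Phi=I+\delta\Sigma$, with $\Sigma=\pm e_i\otimes e_j$ and $i,j\le n$. The third event in $\Omega_s$ is:

- **(E3)** For all such $U$ and $\Phi$, and all integers $|z|\le s^{3/2}$,
$$\tau^\Phi\big(\Phi U\times(z-\lambda,z+\lambda),\{x_d<z\}\big)\ge\sigma|\Phi U|-\delta^2\lambda^n.$$

Translates of $\Phi U$ tile $\mathbb R^n$, so by (2.2) the left side has mean at least $\sigma|\Phi U|$. By Lemma 3.1, (E3) fails with probability at most $C\exp(-c\sqrt s)$.

By (i), gluing $A$ to the plane at height $b$ or $\lfloor b\rfloor$ along $\partial U\times\mathbb R$ costs at most $C\delta^2\lambda^n$. So minimality and (E2) give the first of the following bounds, and (E3) gives the second:
$$\mu_A(U\times\mathbb R)\le(\sigma+C\delta^2)\lambda^n,\qquad\mu^\Phi_{\Phi A}(\Phi U\times\mathbb R)\ge(\sigma+\delta\sigma\operatorname{tr}\Sigma-C\delta^2)\lambda^n .$$
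Subtract them and apply Lemma 4.1, with both signs of $\Sigma$. We obtain
$$\Big|\int_{\Gamma\cap(U\times\mathbb R)}T_{ij}-\sigma\delta_{ij}\lambda^n\Big|\le C\delta s^{2\gamma}\lambda^n=Cs^{-3\gamma}\lambda^n .$$
Replacing $\chi_s$ by its mean on each $U$ changes the integral in (ii) by at most $C(\lambda/s)s^\gamma$. Summing over $U$ proves (ii). ∎

## 6. The height of periodic minimizers

### 6.1 The periodic problem

Let $L$ be a large power of $2$, and let $\mathbb T=\mathbb R^n/L\mathbb Z^n$. Take noise with horizontal periods $L$ and vertical period $L'=\kappa L$, where $\kappa$ is a power of $2$ fixed below. Let
$$\mathcal E=\inf\{\mu_A(\mathbb T\times\mathbb R):A\subset\mathbb T\times\mathbb R,\ |A\triangle H|<\infty\}.$$

*The infimum is attained.* Minimize $\int a|Dw|$ over one period cell, among $w\in BV_{\rm loc}$ with $w(x+L'e_d)=w(x)-1$. By coarea, this integral equals $\int_0^1\mu_{\{w>u\}}(\mathbb T\times\mathbb R)\,du$, and these level sets are admissible. Conversely, an admissible $A$ gives the function $w=\sum_{k}(1_A(\cdot+kL'e_d)-1_{\{k<0\}})$, whose energy is at most that of $A$. So almost every level set of a minimizing $w$ attains $\mathcal E$. Fix a minimizer $A$.

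*Its lift to $\mathbb R^d$ is an entire minimizer.* Take a competitor on the $j^n$-fold horizontal cover, and add the indicators of its $j^n$ translates. The resulting $j^n$ level sets are admissible on $\mathbb T\times\mathbb R$. By coarea, the competitor has energy at least $j^n\mathcal E$, which is the energy of the lift.

*The heights of $\Gamma$ form an interval of length at most $C_1L$, where $C_1=C_1(d,\Lambda)$.* Since $\mathcal H^n(\Gamma)\le\Lambda L^n$, (2.3) shows that boundedly many balls of radius $L$ cover $\Gamma$. Suppose a horizontal slice missed $\Gamma$ and had parts of $\Gamma$ on both sides. Then filling everything below the slice, or emptying everything above it, would lower the energy.

We fix $\kappa\ge4(C_1+3)$. Choose the integer $m$ so that the height function
$$\varphi(x')=\int\big(1_A(x',u)-1_{\{u<m\}}\big)\,du$$
has mean in $[0,1)$ over $\mathbb T$. For $r\ge1$, put
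$$h_r(x')=1+\sup\{|y_d-m|:y\in\Gamma,\ |y'-x'|\le r\},\qquad h=h_1,$$
$$\Xi_r(x')=\sup\{\Xi(y):y\in\Gamma,\ |y'-x'|\le r\}.$$
In this section $\langle\cdot\rangle$ denotes expectation together with averaging over $x'\in\mathbb T$, and $\|\cdot\|_p$ is the corresponding norm. Note that $h\le C_1L+2$. Covering by unit balls gives
$$\|h_r\|_q\le(Cr^n)^{1/q}\|h\|_q. \tag{6.1}$$

**Proposition 6.1.** *If $d\ge6$, then $\|h\|_p\le Cp^C$ for all $p\ge2$. If $d\le5$, then $\|h\|_p\le Cp^CL^{(5-d)/4}$ for all $p\ge\log L$. The constants do not depend on $L$.*

### 6.2 Two lemmas

The first lemma shows that selecting the height $m$ hardly biases the local environment.

**Lemma 6.2.** *Let $Y(x)$ be a stationary function of the noise in $B_R(x)$, with $R\ge1$. Then*
$$|\langle Y(x',m)\rangle-\mathbb EY|\le C\big(R^nL^{1-n}\,\mathbb EY^2\big)^{1/2}.$$
*If $0\le Y\le1$, the left side is also at most $C((R/L)^n\log L)^{1/2}$.*

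*Proof.* For a fixed height $j$, the horizontal average of $Y(\cdot,j)$ is an average of empirical means of at least $c(L/R)^n$ independent copies of $Y$. Its variance is thus at most $C(R/L)^n\mathbb EY^2$. If $0\le Y\le1$, it is sub-Gaussian with variance parameter $C(R/L)^n$. Take the maximum over the $L'$ values of $j$. ∎

Let $\Xi^*(x)=\sup_{B_2(x)}\Xi$. Then
$$\Xi_1(x')^q\le2h(x')^2\sum_{j\in\mathbb Z}(1+j^2)^{-1}\Xi^*(x',m+j)^q .$$
By Cauchy–Schwarz, Lemma 6.2 and covering,
$$\|\Xi_r\|_q\le C\sqrt q\,\big(r^n\|h\|_4^2\big)^{1/q}. \tag{6.2}$$

Below, $\mathcal S$ is computed on $\mathbb T\times\mathbb R$, and $n\times n$ matrices are extended by zero to $d\times d$ matrices.

**Lemma 6.3 (bending estimate).** *Let $p\ge2$ and $q\ge4p$. Let $r$ be a power of $2$ with $\max(1,c\|h\|_q)\le r\le L$. Let $\eta\in C^\infty(\mathbb T)$ be supported within distance $Cr$ of $0$, with $|\nabla^j\eta|\le Cr^{1-j}$ for $0\le j\le d+3$. Then*
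$$W_\eta(x'):=\mathcal S\big((y_d-m)\nabla^2\eta(y'-x')\big)\qquad\text{satisfies}\qquad\|W_\eta\|_p\le Cq\,r^{3n/4+C/q}.$$

*Proof.* Fix $x'$, and write $\eta$ for $\eta(\cdot-x')$. The bending field
$$v(y)=\big(-(y_d-m)\nabla\eta(y'),\ \eta(y')\big)$$
has $e(v)=-(y_d-m)\nabla^2\eta$, because the mixed entries cancel. So $W_\eta=-\mathcal S(e(v))$.

The height $m$ is random, so we split $v$ into deterministic pieces. Take a smooth partition of unity $\vartheta_k(y_d)=\vartheta(y_d/r-k)$, $k\in\mathbb Z$, with $\vartheta$ supported in $(-1,1)$. Then
$$v=\sum_k\big[v_k+(m/r-k)v'_k\big],$$
where
$$v_k=\vartheta_k\cdot\big(-(y_d-kr)\nabla\eta,\ \eta\big),\qquad v_k'=\vartheta_k\cdot(r\nabla\eta,\ 0).$$
These fields satisfy the hypothesis of Lemma 4.1. They are supported in a box $V_k$ of diameter at most $Cr$ and height $2r$.

Put $N=1+h_{Cr}(x')/r$. At most $CN$ of the boxes lie within distance $3$ of $\Gamma$. Only these contribute, and each has $|m/r-k|\le CN$. By the choice of $\kappa$, no other vertical periodic copy of such a box comes near $\Gamma$. We may therefore replace the contributing fields by their periodizations.

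Let $\tilde v$ be one of these periodized fields. Let $\delta=cr^{-n/4}$ and $\Phi_\pm=\mathrm{id}\pm\delta\tilde v$. The set $\Phi_\pm A$ is admissible, so Lemma 4.1 gives
$$\mathcal E(\xi^{\Phi_\pm})\le\mathcal E(\xi)\pm\delta\,\mathcal S(e(\tilde v))+C\delta^2r^n\,\Xi_{Cr}^2 .$$
Let $\mathcal D$ be the maximum of $|\mathcal E(\xi^{\Phi_\pm})-\mathcal E(\xi)|$ over both signs and all the periodized fields. Then
$$|W_\eta|\le CN^2\big(r^{n/4}\mathcal D+r^{3n/4}\,\Xi_{Cr}^2\big).$$
Summing Lemma 4.2 over the boxes in one period gives $\langle\mathcal D^q\rangle\le(Cq\,r^n)^{q/2}\langle N\rangle$. By (6.1) and (6.2), $\|N\|_q\le Cr^{n/q}$ and $\|\Xi_{Cr}\|_q\le C\sqrt q\,r^{C/q}$. Hölder's inequality concludes the proof. ∎

### 6.3 Proof of Proposition 6.1

Let $q=Kp$, where $K$ is a large constant. Let $s$ be the least power of $2$ with $s\ge\max(s_0,\|h\|_q)$; then $s\le\kappa L$. Periodize $\chi_s$, and set
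$$\varphi_s=\varphi*\chi_s,\qquad M_{ij}(x')=\mathcal S\big((y_d-m)\,\chi_s(y'-x')\,\tfrac12(e_i\otimes e_j+e_j\otimes e_i)\big),\quad i,j\le n .$$

**Step 1: comparing $M$ and $h$ with $\varphi_s$.** We claim that
$$\|M-\sigma\varphi_sI\|_p+\big\|h-|\varphi_s|\big\|_p\le Cp^Cs^{1-\gamma}. \tag{6.3}$$

Call $(\xi,x')$ good if $h_{s^2}(x')\le s^{1+\gamma}$ and the translate of $\Omega_s$ to $(x',m)$ occurs. At a good point, Proposition 5.1 applies. It gives $\varphi_s=b+O(s^{1-20\gamma})$ and $h=|b|+O(s^{1-20\gamma})$. Also, the area of $\Gamma$ over $B'_{2s}(x')$ is at most $Cs^n$. By (4.1),
$$M_{ij}=\int_\Gamma(y_d-m)\chi_sT_{ij}+O(s^{2\gamma})=b\int_\Gamma\chi_sT_{ij}+O(s^{1-19\gamma})=\sigma b\,\delta_{ij}+O(s^{1-\gamma}).$$
So both differences in (6.3) are $O(s^{1-\gamma})$ at good points.

By Markov's inequality, (6.1) and Lemma 6.2,
$$\langle1_{\rm bad}\rangle\le Cs^{2n-\gamma q}+Cs^ne^{-s^\gamma/2}.$$
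If $K\ge2(n+1)/\gamma$, this gives $\|1_{\rm bad}\|_{2p}\le Cp^Cs^{-1}$.

At every point, (2.3) and (4.1) give
$$|M|+|\varphi_s|+h\le Cs\,(1+h_{Cs}/s)^2\,\Xi_{Cs}.$$
By (6.1) and (6.2), the right side has $L^{2p}$ norm at most $Cp^Cs^{1+C/q}$. For large $K$, the bad points thus contribute at most $Cp^Cs^{1/2}$. This proves (6.3).

**Step 2: the equation for the height.** Let $\mathcal G$ solve $\Delta\mathcal G=\chi_s-L^{-n}$ on $\mathbb T$, and define $W_{\mathcal G}$ as in Lemma 6.3. This function has mean zero and satisfies $\Delta W_{\mathcal G}=\sum_{i,j}\partial_{ij}M_{ij}$. Therefore
$$\sigma(\varphi_s-\operatorname{mean}\varphi)=W_{\mathcal G}-\sum_{i,j}\Delta^{-1}\partial_{ij}(M_{ij}-\sigma\varphi_s\delta_{ij}).$$
The operators $\Delta^{-1}\partial_{ij}$ have norm at most $Cp$ on $L^p(\mathbb T)$ for $p\ge2$, uniformly in $L$, by the Calderón–Zygmund theorem. With (6.3), we obtain
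$$\|h\|_p\le Cp^Cs^{1-\gamma}+\|W_{\mathcal G}\|_p. \tag{6.4}$$

**Step 3: summing over scales.** The function $\chi_r-\chi_{2r}$ is radial and has integral zero. By Newton's theorem, it is the Laplacian of a smooth function supported in $B'_{2r}$. Write the periodization of that function as $r^{1-n}\eta_r$, for dyadic $r$ with $s\le r<L$. Let $L^{1-n}\eta_L$ be the mean-zero periodic function whose Laplacian is $\chi_{\max(s,L)}-L^{-n}$.

By scaling, each $\eta_r$ satisfies the hypotheses of Lemma 6.3. Moreover $\mathcal G=\text{const}+\sum_rr^{1-n}\eta_r$. Hence
$$\|W_{\mathcal G}\|_p\le Cp\sum_{1\le r\le L,\ r\text{ dyadic}}r^{1-n/4+C/q}.$$
If $n\ge5$ and $K$ is large, the sum is bounded. If $n\le4$ and $p\ge\log L$, it is at most $CpL^{1-n/4}$.

**Step 4: iteration.** Put $Y_p=\max(1,\|h\|_p)$ if $n\ge5$, and $Y_p=\max(1,L^{n/4-1}\|h\|_p)$ if $n\le4$. By (6.4) and Step 3, in the stated range of $p$,
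$$Y_p\le Cp^C\,Y_{Kp}^{1-\gamma}.$$
Since $Y_{p'}\le CL$ for every $p'$, iteration gives
$$\log Y_p\le\sum_{j<k}(1-\gamma)^j\log\big(C(K^jp)^C\big)+(1-\gamma)^k\log(CL).$$
Letting $k\to\infty$ gives $Y_p\le Cp^C$. ∎

## 7. Proofs of Theorem 1(a) and Theorem 2

*Proof of Theorem 1(a).* Recentre the periodic pair $(a,A)$ at $(x',m)$, with $x'$ uniform on $\mathbb T$. The resulting law is horizontally stationary. By Lemma 6.2, as $L\to\infty$ the law of the recentred medium converges locally in total variation to that of the medium on $\mathbb R^d$.

Together with (2.3), this makes the joint laws tight in $C(\mathbb R^d)\times L^1_{\rm loc}$. Take a subsequential limit. Entire minimality is preserved, by lower semicontinuity and gluing.

The essential supremum in the theorem is lower semicontinuous in $L^1_{\rm loc}$, and before the limit it is at most $h$. By Proposition 6.1, its $L^p$ norms are at most $Cp^C$. This gives the tail bound and, with (2.3), the moment condition in the definition. ∎

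**Lemma 7.1.** *Let $A$ be a plane-like minimizer, in any dimension. For $t\ge4$ there is a random set $A_t$ with $A_t\triangle H\Subset Q_{t,t}$ and*
$$\mathbb E\mu_{A_t}(Q_{t,t})\le\sigma t^n+Ct^{n-1},\qquad\mathbb E\mathcal H^n(\partial^*A_t\cap Q_{t,t}\setminus\Gamma)\le Ct^{n-1}.$$
*The constant $C$ may depend on the law of $A$.*

*Proof.* By stationarity, $\Gamma$ almost surely gives no mass to a fixed vertical hyperplane. The trace of $A\triangle H$ on the lateral boundary of $Q_{t,\ell}$ has expected measure at most $Ct^{n-1}$. By Fubini, every interval of length $t/4$ contains an $\ell$ for which the same holds on the top and bottom faces.

Choose such an $\ell\ge t$. Minimality gives $\mathbb E\mu_A(Q_{t,\ell})\le t^n\mathbb EX_{t,t}+Ct^{n-1}$. Letting $t\to\infty$ shows that $\mathbb E\mu_A(\mathcal C)\le\sigma$.

Now let $A_t$ equal $A$ in $Q_{t-1,\ell}$ and $H$ outside, for a suitable $\ell\in(t/2,t)$. ∎

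*Proof of Theorem 2.*

**The bias.** The bound $\mathbb EX_{t,t}\ge\sigma$ follows from (2.2). The upper bound for $d\ge6$ follows from Theorem 1(a) and Lemma 7.1.

**Flat boxes.** Let $\mathcal B$ be the event that some minimizer in $Q_{4t,4t}$ differs from $H$ there only within $\{|x_d|\le\ell/8\}$. Suppose that both vertical translates of $\mathcal B$ by $\pm\ell/8$ occur. Then near $Q_{t,t}$ there are minimizers $A^\pm$ with
$$\{x_d<-\ell/4\}\subset A^-\subset H\subset A^+\subset\{x_d<\ell/4\}.$$

Let $E$ be a competitor for $X_{t,t}$. The set $E\cup A^+$ is a compact modification of $A^+$. By (2.1), the energy of $E\cap A^+$ is at most that of $E$. In the same way, taking the union with $A^-$ does not increase the energy. The resulting set is a competitor for $X_{t,\ell}$. Therefore
$$\mathbb P(X_{t,\ell}\ne X_{t,t})\le2\,\mathbb P(\mathcal B^c).$$

For $d\ge6$, Theorem 1(a) and a union bound give $\mathbb P(\mathcal B^c)\le Ct^n\exp(-\ell^c)$.

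For $d\le5$, take $L$ of order $t(\log t)^2$. Apply Proposition 6.1 and (6.1) with exponent $\log L$. With probability $1-o(1)$, we get $\sup_{\mathbb T}h\le L^{(5-d)/4}(\log L)^C$. So $\mathcal B$ holds at $(x',m)$ with probability $1-o(1)$. The second bound in Lemma 6.2 then gives $\mathbb P(\mathcal B)=1-o(1)$.

**Optimality of $1/t$.** Glue near-optimal competitors in $t$-cubes that tile the mid-plane of a huge cube. On the interior walls, choose $ct^{n-1}$ points per cube at height $0$, at mutual distance at least $5$. Near each chosen point $x$, the trace of the glued set on the wall is a half-space. By the trace and Poincaré inequalities, its perimeter in $B_1(x)$ is at least $c(d)$.

The field $G$ has full support in $C(\overline{B_2(x)})$, because $\hat\rho\ne0$ almost everywhere. So with positive probability, $a\ge\frac12\sup F$ on $B_1(x)$ and $a\le2\inf F$ on $\partial B_2(x)$. If $\sup F/\inf F$ is large, removing $B_2(x)$ from the set then saves at least one unit of energy. Hence $\sigma\le\mathbb EX_{t,t}-c/t$. ∎

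## 8. Nonexistence for $d\le5$: proof of Theorem 1(b)

The argument is of Imry–Ma and Aizenman–Wehr type [AW]. We shift the noise vertically over a region of width $r$. If the surface is localized, the ground energy changes by order $r^{n/2}$. On the other hand, at a suitable scale, bending the surface along with the noise changes it by only $o(r^{n-2})$.

Suppose a plane-like minimizer exists. We may assume $\int\rho>0$. Constants may now depend on the law of this minimizer. We choose parameters in the order $K,J,j_0,Z,\lambda,L$. The scale $r$ ranges over $j_0$ consecutive powers of $2$, all at least $2K+J+1$. We take $Z\ge3r$ for all these scales, $0<\lambda\le Z^{-2}$, and $L$ very large.

**Step 1: a localized ground state.** Let $V(x_d)=\min(x_d^2,Z^2)$. Let $\mathcal E$ be the minimum of
$$\int_{\partial^*A\cap\overline{Q_{L,L}}}(a+\lambda V)\,d\mathcal H^n$$
over sets equal to $H$ outside $Q_{L,L}$. From now on, $\Gamma$ denotes the minimizing surface in $\overline{Q_{L,L}}$, and $\mathcal S$ refers to it. Comparison with $H$ in balls gives the upper bound in (2.3).

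Lemma 7.1 gives $\mathbb E\mathcal E\le\sigma L^n+C\lambda L^n+CL^{n-1}$. Since $\mathbb EX_{L+1,L+1}\ge\sigma$, we also have $\mathbb E\int_\Gamma a\ge\sigma L^n-CL^{n-1}$. Thus, for $L\ge1/\lambda$,
$$\mathbb E\int_\Gamma V\le C_*L^n, \tag{8.1}$$
where $C_*$ is independent of all the parameters.

Take $\eta\in C_c^\infty(B_2')$ equal to $1$ on $B_1'$, and $\vartheta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $x'\in Q'=(-L/2+3r,L/2-3r)^n$, put $\eta_r(y')=\eta((y'-x')/r)$ and
$$v(y)=\vartheta(y_d/r)\,\big(-y_d\nabla\eta_r,\ \eta_r\big).$$
Let $\Phi_u$ be the flow of $v$. Define
$$\mathcal D=\mathcal E(\xi)-\mathcal E(\xi^{\Phi_K}),\qquad\langle\,\cdot\,\rangle=L^{-n}\int_{Q'}\mathbb E[\,\cdot\,]\,dx'.$$

**Step 2: a lower bound on $\mathcal D$.** Let $\psi$ be the indicator of $B'_r(x')\times(-K/2,K/2)$, and let $\psi_K=\psi(\cdot-Ke_d)$. On the support of $\psi$, the map $\Phi_K$ is translation by $Ke_d$. Hence $\xi(\psi)=\xi^{\Phi_K}(\psi_K)$. Gaussian integration by parts and Lemma 4.2 give
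$$\mathbb E[\mathcal D\,\xi(\psi)]=\mathbb E\int_\Gamma F'(G)\;\rho*(\psi-\psi_K).$$

Integrate the weight $\rho*(\psi-\psi_K)(y)$ over $x'\in Q'$. The result is bounded by $Cr^n$ and vanishes for $|y_d|>2K$. It equals $|B_r'|\int\rho$ when $|y_d|\le K/2-1$ and $y$ is at distance at least $5r$ from the lateral boundary. By (8.1) and the upper density bound, the rest of $\Gamma\cap\{|y_d|\le2K\}$ has expected area at most $CL^n/K^2+CKrL^{n-1}$.

Almost every vertical line through the cube meets $\Gamma$. Let $J_0=2\sqrt{C_*}$. By (8.1), an expected fraction of at least $3/4$ of these lines meet $\Gamma$ at a height $|y_d|\le J_0$. On any fixed line, $\min_{|y_d|\le J_0}F'(G)\ge c$ with probability at least $3/4$. Hence
$$\mathbb E\int_{\Gamma\cap\{|y_d|\le J_0\}}F'(G)\ge cL^n.$$

We now fix $K$ large, and let later constants depend on it. For large $L$ we get $\langle\mathcal D\,\xi(\psi)\rangle\ge cr^n$. Since $\langle\xi(\psi)^2\rangle\le Cr^n$, it follows that $\langle\mathcal D^2\rangle\ge cr^n$. Lemma 4.2 gives $\langle\mathcal D^4\rangle\le Cr^{2n}$. By Hölder's inequality,
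$$\langle|\mathcal D|\rangle\ge\langle\mathcal D^2\rangle^{3/2}\langle\mathcal D^4\rangle^{-1/2}\ge cr^{n/2}. \tag{8.2}$$

**Step 3: an upper bound on $\mathcal D$.** Use the deformed minimizer as a competitor. By Lemma 4.1, as $\delta\downarrow0$,
$$\mathbb E\big(\mathcal E(\xi^{\Phi_\delta})-\mathcal E(\xi)\big)_+\le\delta\big(\mathbb E|\mathcal S(e(v))|+C\lambda Z^2r^n\big)+O(\delta^2).$$
The increment has mean zero, so its $L^1$ norm is twice the left side. Successive increments along the flow have the same law. Summing them and letting $\delta\to0$, we obtain
$$\langle|\mathcal D|\rangle\le2K\big(\langle|\mathcal S(e(v))|\rangle+C\lambda Z^2r^n\big). \tag{8.3}$$
Split $\mathcal S=\mathcal S_\le+\mathcal S_>$ according to whether the point of $\Gamma$ has $|y_d|\le J$.

*The high part.* We have $e(v)=-y_d\nabla^2\eta_r$ for $|y_d|\le r$, and $\|\nabla v\|_{C^{d+1}}\le C/r$ everywhere. So
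$$\|e(v)\|_{C^{d+1}(B_1(y))}\le C(1+|y_d|)r^{-2},$$
and this norm vanishes unless $|y'-x'|\le 3r$ and $|y_d|\le3r$.

Use (4.1) and the inequality $\Xi|y_d|\le|y_d|^{3/2}+\Xi^7|y_d|^{-2}$. We bound the first term by (8.1), and the second by summing over unit cubes. This gives
$$\langle|\mathcal S_>(e(v))|\rangle\le Cr^{n-2}L^{-n}\,\mathbb E\int_{\Gamma\cap\{J<|y_d|\le Z\}}\Xi\,|y_d|\le CJ^{-1/2}r^{n-2}. \tag{8.4}$$

*The low part.* The map $M(e)=\mathcal S_\le(y_d\,e(y'))$ is a matrix-valued distribution on $\mathbb R^n$ that does not depend on $r$ or $x'$. Let $k=2d+1$. By (4.1), the upper density bound and Sobolev embedding on unit cubes,
$$\mathbb E\|M\|_{H^{-k}}^2\le C_JL^n.$$
We have $\mathcal S_\le(e(v))=-M(\nabla^2\eta_r)$, which is a convolution in the variable $x'$. Moreover,
$$\sum_{r\ge1\text{ dyadic}}\big|\widehat{\nabla^2\eta}(r\omega)\big|^2\le C(1+|\omega|)^{-2k}.$$
Plancherel's theorem gives $\sum_rr^{4-2n}\langle\mathcal S_\le(e(v))^2\rangle\le C_J$. So at least one of our $j_0$ scales satisfies
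$$\langle|\mathcal S_\le(e(v))|\rangle\le(C_J/j_0)^{1/2}\,r^{n-2}. \tag{8.5}$$

**Step 4: conclusion.** At that scale, (8.2)–(8.5) give
$$c\,r^{n/2}\le C\big(J^{-1/2}+(C_J/j_0)^{1/2}+\lambda Z^4\big)\,r^{n-2}.$$
For $n\le4$ we have $r^{n-2}\le r^{n/2}$. Choosing $J$ large, then $j_0$ large, and then $\lambda$ small gives a contradiction. ∎
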